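\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\bbA}{{\mathbb{A}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbF}{{\mathbb{F}}}
\newcommand{\bbO}{{\mathbb{O}}}
\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Fr}{{\mathrm{Fr}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\br}{{\mathrm{br}}}

\begin{document}
\title{Ree and triality groups as Galois groups over $\bbQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let ${}^2G_2(q)$, with $q$ an odd power of $3$, be the Ree groups, and let ${}^3D_4(q)$ be Steinberg's triality groups. In this paper we realize simple groups from both families as Galois groups over $\bbQ$, each with only two ramified primes. We prove the following.
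\begin{enumerate}
\item ${}^2G_2(243)$ is the Galois group of an extension of $\bbQ$ unramified outside $3$ and $5$ (Theorem \ref{T:ree}).
\item For a set of primes $p$ of density $2/3$, the group ${}^3D_4(p)$ is the Galois group of an extension of $\bbQ$ unramified outside $5$ and $p$. This set contains every odd prime $p\not\equiv 13,17 \pmod{20}$ that is a primitive root modulo $13$, such as $7,11,19,41,59,67$ (Theorems \ref{T:explicit} and \ref{T:density}).
\end{enumerate}
The rigidity method gives these groups over cyclotomic fields, see \cite[Chapter II]{MM}. We know of no earlier realization over $\bbQ$ of a simple group ${}^2G_2(q)$, or of ${}^3D_4(q)$ with $q$ odd. The recent realizations of $M_{23}$ \cite{H+}, of $Sz(8)$ (by Biallas, see \cite{Sha}) and of $U_3(8)$ and $U_3(9)$ \cite{Sha} concern groups of order below $10^8$. The order of ${}^2G_2(243)$ is about $5\cdot 10^{16}$, and our proofs involve no new machine computation.

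Our starting point is the paper \cite{MS} of Magaard and Savin. From a form of level $5$ on the anisotropic $G_2$, found in \cite{GS}, and two of its Satake parameters, computed in \cite{LP}, they obtain $G_2(p)$ for a set of primes of density at least $1/18$. Khare, Larsen and Savin \cite{KLS} force a large image by prescribing tame inertia instead. They obtain groups $G_2(p^n)$, but cannot specify $n$. We also prescribe tame inertia, at the prime $5$, and we control the finite field by means of a numerical coincidence. The group $G_2(5)$ has five Deligne--Lusztig characters of degree $12096$, which is the order of $G_2(\bbZ)$. Each of them therefore belongs to exactly one automorphic form.

The main difficulty is that a Ree group is defined by the special isogeny of $G_2$, which exists only in characteristic $3$. We have to show that this isogeny permutes the reductions of the five forms. To do so we lift them to $D_4$ in two ways. The lift in Section 3 is due to Treumann and Venkatesh \cite{TV}, who discovered that it involves the special isogeny; we need a version of it that keeps track of traces. The lift in Section 4 is twisted endoscopy, which does not involve the isogeny. Comparing the two gives the required symmetry. In Section 5 we recognize our groups from characteristic polynomials, using the classification of finite simple groups. Section 6 supplies the Galois representations, and Section 7 treats the Ree group. In Section 8 we find a second form of multiplicity one, this time on $D_4$, on which triality acts as Galois conjugation. It yields the groups ${}^3D_4(p)$.

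Like \cite{MS}, we use Arthur's endoscopic classification \cite{Ar}. It enters only in Section 6, and our theorems depend on it. It rests in turn on the stabilization of the twisted trace formula, including the twisted weighted fundamental lemma; see the introduction of \cite{GT} for a discussion.

\section{Automorphic forms of level 5}

Let $\bbO$ be Coxeter's ring of integral octonions. As a quadratic lattice it is $E_8$. Put $H=\mathrm{Aut}(\bbO)$ and $SO_8=SO(\bbO)$, and let $G$ be the adjoint group of $SO_8$. These are semi-simple group schemes over $\bbZ$, compact over $\bbR$ and split over every $\bbZ_\ell$. The cyclic symmetry of $\mathrm{Tr}(xyz)$ gives an automorphism $\sigma$ of $G$ of order $3$ with $G^\sigma=H$. Over $\bbZ_\ell$ it preserves a pinning. All three groups have class number one, and reduction modulo $2$ gives isomorphisms
\[
H(\bbZ)\cong H(\bbF_2)=G_2(2),\qquad G(\bbZ)\cong G(\bbF_2)=\Omega_8^+(2),
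\]
of groups of orders $12096$ and $174182400$. See \cite{Gr}; for $SO_8$ and $G$ the statement on the class number is the uniqueness of the even unimodular lattice of rank $8$.

Reduction modulo $5$ is injective on the groups of integral points. The adelic double coset spaces of principal level $5$ are
\[
X=G(\bbZ)\backslash G(\bbF_5),\qquad Y=H(\bbZ)\backslash H(\bbF_5).
\]
Let $M(X)$ and $M(Y)$ be the spaces of complex functions on them. They carry actions of $G(\bbF_5)\rtimes\langle\sigma\rangle$ and of $H(\bbF_5)$, respectively, and semi-simple actions of the spherical Hecke algebras at all $\ell\neq5$.

The dual groups are $\hat G=Spin_8$ and $\hat H=G_2$. Triality acts on $\hat G$, and the inclusion of its fixed points is an embedding $\iota:\hat H\to\hat G$. Let $V$ be the $8$-dimensional representation of $\hat G$ given by the dual of $SO_8\to G$. Over any algebraically closed field, a semi-simple class in $\hat G$ is determined by its characteristic polynomials on $V$ and on the two twists of $V$ by triality. Also $\iota$ is injective on semi-simple classes. Both facts follow by looking at the fundamental characters.

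Fix a prime $p\neq 2,5$ and an isomorphism $\bbC\cong\bar\bbQ_p$, and put $k=\bar\bbF_p$. A \emph{system} for $G$ is a family $c=(c_\ell)_{\ell\neq5,p}$ of semi-simple classes in $\hat G(k)$. The Satake isomorphism at $\ell$ is defined over $\bbZ[1/\ell]$ for our groups, so the Satake parameters of an eigenform reduce to a system. Let $M(X)_c$ be the span of the eigenforms that reduce to $c$. We use the same notation for $H$.

We need two facts about a finite reductive group over $\bbF_5$. Its irreducible characters are partitioned into Lusztig series $\mathcal E(s)$, indexed by the semi-simple classes $s$ of the dual finite group.
\begin{itemize}
\item[(DL)] On semi-simple elements, a character in $\mathcal E(s)$ takes values in $\bbQ(\zeta_n)$, where $n$ is the order of $s$ \cite[Corollary 7.6]{DL}.
\item[(BM)] If characters in $\mathcal E(s)$ and $\mathcal E(s')$ lie in one $p$-block, then the prime to $p$ parts of $s$ and $s'$ are conjugate \cite{BM}.
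\end{itemize}

Finally, $H(\bbF_5)$ has a maximal torus of order $5^2+5+1=31$. It is a Sylow subgroup of both $H(\bbF_5)$ and $G(\bbF_5)$. Its non-trivial elements are regular in $H$, and hence in $G$, since roots of $G$ restrict to roots of $H$. Its normalizer in $H(\bbF_5)$ acts on it through the subgroup $\{\pm1,\pm5,\pm25\}$ of $(\bbZ/31)^\times$. Thus $H(\bbF_5)$ has five classes of elements of order $31$.

\section{Reduction mod 3 and the special isogeny}

In this section $p=3$. Let $\tau$ be the special isogeny of $\hat H$ over $k$. It pulls back short roots to long roots, and $\tau^2$ is the Frobenius map. For odd $n$, the fixed group of $\tau^n$ is ${}^2G_2(3^n)$. Note that $\tau$ permutes the systems for $H$. The method of this section is that of \cite{TV}.

\begin{lemma}\label{L:fixed}
The natural map $Y\to X^\sigma$ is a bijection.
\end{lemma}
\begin{proof}
It is injective because $G(\bbZ)\cap H(\bbF_5)=H(\bbZ)$. Suppose that $G(\bbZ)g$ is fixed by $\sigma$. Then $g\sigma g^{-1}$ is the reduction of an element $\delta\in G(\bbZ)\sigma$ of order $3$. The fixed space of $\delta$ on the Lie algebra has dimension $14$ modulo $5$, hence also modulo $2$. There are two classes of elements of order $3$ in $G(\bar\bbF_2)\sigma$, with centralizers of types $G_2$ and $A_2$. So $\delta$ is conjugate to $\sigma$ over $\bar\bbF_2$. Since $H$ is connected, Lang's theorem gives $\beta\in G(\bbF_2)=G(\bbZ)$ with $\delta=\beta\sigma\beta^{-1}$. Then $\beta^{-1}g\in H(\bbF_5)$.
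\end{proof}

\begin{lemma}\label{L:satake}
Let $\ell\neq3$ and $K=G(\bbZ_\ell)$. The $\sigma$-fixed points of $G(\bbQ_\ell)/K$ are $H(\bbQ_\ell)/H(\bbZ_\ell)$. Let $f$ be a $\sigma$-invariant element of the spherical Hecke algebra of $G(\bbQ_\ell)$ over $k$, and $f_H$ its restriction to $H(\bbQ_\ell)$. Their Satake transforms satisfy
\[
\hat f_H(\tau x)=\hat f(\iota x)
\]
for every semi-simple $x\in\hat H(k)$.
\end{lemma}
\begin{proof}
Let $TU$ be the Borel subgroup of the pinning, and $\Lambda=X_*(T)$. The set $G(\bbQ_\ell)/K$ is the disjoint union of the orbits $S_\lambda=U(\bbQ_\ell)\lambda(\ell)K/K$, for $\lambda\in\Lambda$. Fixed points occur only if $\lambda\in\Lambda^\sigma$. In that case the stabilizer of $\lambda(\ell)K$ in $U(\bbQ_\ell)$ is a pro-$\ell$ group, so it has trivial $H^1$ for $\langle\sigma\rangle$. Hence $S_\lambda^\sigma$ is a single orbit of $U^\sigma(\bbQ_\ell)$. This proves the first assertion.

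We have $\hat f=\sum a_\lambda e^\lambda$, where $a_\lambda=\ell^{-\langle\rho_G,\lambda\rangle}\sum_{y\in S_\lambda}f(y)$. If $\lambda\in\Lambda^\sigma$, then only the fixed points contribute to this sum in characteristic $3$. Moreover $\langle\rho_G-\rho_H,\lambda\rangle$ is even, as it equals $0$ and $2$ on the simple coroots of $H$, and $\ell^2=1$ in $k$. Therefore $\hat f_H=\br(\hat f)$, where
\[
\br:k[\Lambda]^\sigma\to k[\Lambda^\sigma]
\]
deletes the monomials not fixed by $\sigma$. This is a ring homomorphism, with kernel $(1+\sigma+\sigma^2)k[\Lambda]$. Writing $N=1+\sigma+\sigma^2$ on $\Lambda$, we get
\[
\hat f_H^{\,3}=\br(\hat f\cdot\sigma\hat f\cdot\sigma^2\hat f)=\sum a_\lambda^3\,e^{N\lambda},
\]
since the other terms of the product fall into sums of the form $\phi+\sigma\phi+\sigma^2\phi$.

Let $j$ be the map of dual tori given by $N:\Lambda\to\Lambda^\sigma$. In the usual coordinates the weights of $V$ are $\pm e_i$, and
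\[
Ne_1=(2,1,1,0),\quad Ne_2=(1,2,-1,0),\quad Ne_3=(1,-1,2,0),\quad Ne_4=0.
\]
The six non-zero vectors $\pm Ne_i$ are the long roots of $\hat H$. So $j(y)$ and $\iota\tau(y)$ have the same eigenvalues on $V$. Both are fixed by $\sigma$, hence they are conjugate. In particular $j(\tau x)$ is conjugate to $\iota(x)^3$, and $\hat f_H(\tau x)^3=\hat f(\iota x)^3$.
\end{proof}

\begin{prop}\label{P:smith}
For every system $c$ for $H$, and every $h\in H(\bbF_5)$ of order prime to $3$,
\[
\tr(h\sigma\mid M(X)_{\iota c})=\tr(h\mid M(Y)_{\tau c}).
\]
\end{prop}
\begin{proof}
Let $\mathcal O$ be the ring of integers of a large finite extension of $\bbQ_3$, with uniformizer $\varpi$. For an $\mathcal O[\langle\sigma\rangle]$-module $L$ put
\[
L(\sigma)=L^\sigma/\bigl(\varpi L^\sigma+(1+\sigma+\sigma^2)L\bigr).
\]
Let $L$ be the module of $\mathcal O$-valued functions on $X$. By Lemma \ref{L:fixed}, restriction identifies $L(\sigma)$ with the space of $\mathcal O/\varpi$-valued functions on $Y$. A $\sigma$-invariant Hecke operator $f$ at $\ell\neq3,5$ acts on it as $f_H$, because the cosets not fixed by $\sigma$ contribute in threes.

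Decompose $L$ into its localizations under the algebra generated by these operators. A character of the Hecke algebra at $\ell$ is determined, up to $\sigma$, by its restriction to the $\sigma$-invariants. Since $\iota c_\ell$ is fixed by $\sigma$, the summand $L'$ belonging to $\iota c$ is a lattice in $M(X)_{\iota c}$. By Lemma \ref{L:satake} and the injectivity of $\iota$, the space $L'(\sigma)$ is the reduction of a lattice in $M(Y)_{\tau c}$.

Now $L'$ is a direct summand of a permutation module for $\langle h\rangle\times\langle\sigma\rangle$. So it is a sum of modules $\chi\otimes\mathcal O$ and $\chi\otimes\mathcal O[\langle\sigma\rangle]$, with $\chi$ a character of $\langle h\rangle$. For each such module $P$, the trace of $h\sigma$ on $P$ equals the Brauer character of $P(\sigma)$ at $h$.
\end{proof}

\section{Twisted endoscopy}

We now compare $X$ and $Y$ in characteristic $0$. Let $b$ be the homomorphism from the spherical Hecke algebra of $G$ away from $5$ to that of $H$, given by $\widehat{b(f)}=\hat f\circ\iota$. We use two results.

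The first is the stabilization of the strongly regular elliptic part of the twisted trace formula \cite[6.4, 7.3, 7.4]{KS}. It writes this part as a sum, with non-zero coefficients, over elliptic endoscopic groups $G'$ of the expressions
\begin{equation}\label{E:stable}
\sum_{\gamma}\prod_v\Phi_v(\gamma),\qquad
\Phi_v(\gamma)=\sum_\delta\Delta_v(\gamma,\delta)\,O_\delta(f_v).
\end{equation}
Here $\gamma$ runs over the elliptic, strongly $G$-regular stable classes of $G'(\bbQ)$, and $\delta$ over the local classes with norm $\gamma$.

The second is the twisted fundamental lemma for the whole spherical Hecke algebra. It holds in every residue characteristic by \cite{LMW} and \cite{LW}, which build on the work of Ng\^o and Waldspurger. For the endoscopic group $G_2$, embedded by $\iota$, it says that if $f$ is spherical then $\Phi_\ell(\gamma)$, formed with the function $f\sigma$, is the stable orbital integral of $b(f)$ at $\gamma$.

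\begin{prop}\label{P:endoscopy}
There are a constant $C\neq0$ and a permutation $t\mapsto t'$ of the five classes of elements of order $31$ in $H(\bbF_5)$ such that, for all $f$ and $t$,
\[
\tr(f\cdot t\sigma\mid M(X))=C\cdot\tr(b(f)\cdot t'\mid M(Y)).
\]
\end{prop}
\begin{proof}
The norm identifies the geometric semi-simple classes in $G\sigma$ with those of $G_2$, by way of $T\to T/(1-\sigma)T$. The latter is a maximal torus of $G_2$, and this identification is defined over $\bbZ_5$. Let $t'$ be the norm of $t\sigma$. The map $T^\sigma\to T/(1-\sigma)T$ is an isogeny of degree $3$, equivariant for the Weyl group of $G_2$. So $t\mapsto t'$ permutes the five classes.

The centralizer of $t\sigma$ in $G_{\bbF_5}$ is the centralizer of $t$ in $H$, a torus with $31$ rational points. Let $\phi$ be the characteristic function of the elements of $G(\bbZ_5)\sigma$ whose reduction is conjugate to $t\sigma$. Define $\phi'$ on $H(\bbZ_5)$ in the same way, using $t'$. On $G(\bbA)\sigma$ take the test function equal to $1$ at infinity, $\phi$ at $5$, and $f\sigma$ elsewhere. On $H(\bbA)$ take $1$, $\phi'$ and $b(f)$. Up to fixed non-zero factors, their traces on automorphic forms are the two traces in the statement. Both groups are anisotropic, and $\phi$ and $\phi'$ have strongly regular support. So both traces are given by \eqref{E:stable}.

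Since $\hat G$ and $\hat H$ are simply connected, with trivial Galois action, the centralizers defining endoscopic groups are connected and these groups are split. In both cases the elliptic ones have types $G_2$, $A_2$ and $A_1\times A_1$. A split group of type $A_2$ has no anisotropic maximal torus over $\bbR$, so $\Phi_\infty=0$ for it. A split group of type $A_1\times A_1$ has no maximal torus on whose characters Frobenius acts with order $3$, so $\Phi_5=0$ for it. Only $G_2$ remains, and we compare the local factors of the two sums.

At $\ell\neq5$ they agree by the fundamental lemma. By Lang's theorem, $\phi$ is the characteristic function of $G(\bbZ_5)\sigma$ multiplied by that of the condition ``the norm reduces to the class of $t'$''. This condition depends only on $\gamma$, and the same description applies to $\phi'$. So the factors at $5$ agree by the fundamental lemma for the unit element.

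At infinity the transfer factors are constant, since the endoscopic datum is the principal one and $\sigma$ acts on no factor of type $A_{2n}$. Since $G(\bbR)$ and $H(\bbR)$ are compact and connected, $\gamma$ is the norm of exactly one class if it is elliptic over $\bbR$, and of none otherwise. Thus both functions $\Phi_\infty$ are non-zero multiples of the characteristic function of the elliptic classes.
\end{proof}

\begin{cor}\label{C:symmetry}
Let $p=3$. For every system $c$ for $H$ and every $t$ of order $31$,
\[
\tr(t\mid M(Y)_{\tau c})=C\cdot\tr(t'\mid M(Y)_c).
\]
\end{cor}
\begin{proof}
Only finitely many characters of the Hecke algebra of $G$ occur in $M(X)$ and, through $b$, in $M(Y)$. So we can choose $f$, away from $3$ and $5$, that projects $M(X)$ onto $M(X)_{\iota c}$, while $b(f)$ projects $M(Y)$ onto $M(Y)_c$. Now combine Propositions \ref{P:smith} and \ref{P:endoscopy}.
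\end{proof}

\section{Recognizing ${}^2G_2$ and ${}^3D_4$}

Let $R$ be one of the following subgroups of $\hat G(k)$, viewed in $GL_8(k)$ by means of $V$, and let $m$ be the odd integer listed with it.
\[
\begin{array}{|c|c|c|}
\hline p & R & m\\
\hline 3 & {}^2G_2(243) & 217=7\cdot31\\
\hline \geq7 & {}^3D_4(p) & p^4-p^2+1\\
\hline
\end{array}
\]
In the first case a semi-simple element of $R$ has order dividing $242$, $122$, $217$ or $271$ \cite{Wa}. In the second case $R$ has seven classes of maximal tori. One is cyclic of order $m$, and the orders of the others involve only primes dividing $p^6-1$ \cite{DM}. Here $p$ has order $12$ modulo every prime divisor of $m$. In both cases a Sylow subgroup of $R$ for a prime dividing $m$ is cyclic, and the order of a semi-simple element either divides $m$ or is prime to $m$.

\begin{definition}
A finite subgroup $\Gamma$ of $GL_8(k)$ is locally in $R$ if it is completely reducible and each of its elements has the characteristic polynomial of an element of $R$.
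\end{definition}

For such $\Gamma$, the order of every semi-simple element is the order of an element of $R$. In particular,
\begin{itemize}
\item[$(*)$] if an element of prime order dividing $m$ commutes with an element of prime order $r\neq p$, then $r$ divides $m$.
\end{itemize}
This is the kind of condition studied by Gruenberg and Kegel, and the proof below follows the usual pattern for groups with a disconnected prime graph.

\begin{prop}\label{P:recognition}
Let $\Gamma$ be locally in $R$, of order divisible by a prime $N>8$ that divides $m$. Assume that $\Gamma$ contains an element $z$ that has order $31$ in the first case, and order $13$ with eight distinct eigenvalues in the second. Then either $\Gamma\cong R$, or $\langle z\rangle$ is normal in $\Gamma$ and its order divides $m$.
\end{prop}
\begin{proof}
Let $u\in\Gamma$ have order $N$. We begin with two remarks. First, an element of prime order greater than $8$ centralizes every abelian $p'$-subgroup that it normalizes, since it must fix each weight space.

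Second, an $r$-subgroup of $\Gamma$ is cyclic if $r\mid m$. Otherwise $\Gamma$ contains $A\cong(\bbZ/r)^2$. All non-trivial elements of $A$ have fixed spaces of the same even dimension $d$, because this is so for the elements of order $r$ in $R$. If $d_0=\dim V^A$, then sorting the weights of $A$ by their kernels gives $8-d_0=(r+1)(d-d_0)$. As $r\geq7$, this forces $d_0=0$ and $d=1$, a contradiction.

Suppose that the Fitting subgroup $F$ of $\Gamma$ is non-trivial. Its order is prime to $p$ by complete reducibility. The element $u$ centralizes the center of $F$, so all prime divisors of $|F|$ divide $m$ by $(*)$. Hence $F$ is cyclic, and it commutes with no involution. It follows that $\Gamma$ has no quasi-simple subnormal subgroup, and so $F$ contains its centralizer. But $z$ centralizes $F$. Thus $z\in F$, and we are in the second alternative.

Now suppose that $F=1$. The generalized Fitting subgroup is then a product of non-abelian simple groups. There are at most $8$ factors, since commuting involutions can be diagonalized. So $u$ normalizes each factor $S$. If $N$ did not divide $|S|$, then $u$ would act on $S$ trivially or as a field automorphism \cite{GLS}, and would centralize an involution. Hence $N$ divides the order of each factor. By $(*)$ there is only one factor, and $S\subseteq\Gamma\subseteq\mathrm{Aut}(S)$.

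The simple group $S$ has a faithful representation of degree $8$ over $k$. By \cite{HM}, if $S$ is not of Lie type in characteristic $p$, then no prime greater than $19$ divides $|S|$, and $13$ divides $|S|$ only if $S=L_2(13)$. Since $N=31$ or $N\equiv1\pmod{12}$, only $L_2(13)$ is possible, in the second case. Then $z$ is conjugate to $z^3$. But the eight eigenvalues of $z$ are distinct and closed under inversion, so they are primitive $13$th roots of unity, and on these cubing has orbits of length $3$. This is a contradiction. So $S$ is of Lie type over a field with $q=p^n$ elements.

In the first case $S$ has no element of order $4$, so it does not contain $SL_2(3)$. Thus $S=L_2(q)$ or ${}^2G_2(q)$. The order of $3$ modulo $31$ is $30$. If $S=L_2(q)$, then $15\mid n$ and $13$ divides $|S|$, whereas $13$ does not divide $|R|$. If $S={}^2G_2(q)$, then $5\mid n$, and $S$ has an element of order $q-1$. Hence $q-1\leq271$ and $n=5$. Finally $|\mathrm{Out}(S)|=5$ does not divide $|R|$, so $\Gamma=S$.

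In the second case an odd prime divisor of $p^2+1$ does not divide $|R|$, so it does not divide $|S|$. Unless $S$ has type ${}^3D_4$, the order of its simply connected form is a power of $p$ times a product of factors $q^d\pm1$, and it has the same prime divisors as $|S|$. One of these factors is divisible by $N$. So it is $q^d-1$ with $12\mid nd$, or $q^d+1$ with $nd\equiv6\pmod{12}$. Either way it is divisible by $p^2+1$, which is impossible. Thus $S={}^3D_4(q)$. This group has an element of order $q^4-q^2+1$, which exceeds the order of every torus of $R$ if $n>1$. So $S\cong R$. The non-trivial $8$-dimensional representations of $R$ over $k$ are $V$ and its two twists, and $\mathrm{Out}(R)\cong\bbZ/3$ permutes them cyclically. Hence $\Gamma=S$.
\end{proof}

\section{Galois representations}

We consider irreducible characters of $G(\bbF_5)$ in a series $\mathcal E(s)$, with $s\in\hat G(\bbF_5)$, in one of the following two situations.
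\begin{itemize}
\item[(a)] $p=3$, and the order of $s$ is divisible by $31$.
\item[(b)] $p\geq7$, $p\neq13$, and $s$ has order $13$, with eight distinct eigenvalues on $V$.
\end{itemize}

\begin{prop}\label{P:galois}
Assume that $M(X)_c$ contains a character as in {\rm (a)} or {\rm (b)}. Then there is a continuous semi-simple representation
\[
\bar\rho:\Gal(\bar\bbQ/\bbQ)\to GL_8(k),
\]
unramified outside $5$ and $p$, such that $\bar\rho(\Fr_\ell)$ has the characteristic polynomial of $c_\ell$ on $V$ for all $\ell\neq5,p$. The image of inertia at $5$ is tame, hence cyclic. It contains an element $z$ of order $31$ in case {\rm (a)}, and of order $13$ with eight distinct eigenvalues in case {\rm (b)}.
\end{prop}
\begin{proof}
Take an eigenform in $M(X)_c$ of the given isotypic type, not vanishing at the identity, and pull it back to $SO_8$. We obtain a form of level $5$ and trivial weight, whose Satake parameters and Lusztig series are given by the images under $Spin_8\to SO_8$.

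We first change the weight. Let $n=|SO_8(\bbF_p)|$ and $\mu=(4,3,2,1)$. Consider the line bundle of weight $\mu$ on the flag variety over $k$. The product of the $SO_8(\bbF_p)$-translates of a non-zero section is a non-zero invariant section of weight $n\mu$. So the representation of highest weight $n\mu$ has a lattice whose reduction contains the trivial $SO_8(\bbF_p)$-module. At level $5$ the arithmetic stabilizers are trivial, and the formation of automorphic forms is exact in the coefficients. Hence there is an automorphic representation $\pi$ of $SO_8$, of weight $n\mu$ and level $5$, with the same system modulo $p$, such that $\pi_5$ contains a character $\Theta$ of $SO_8(\bbF_5)$ in the same $p$-block as before. Let $\Theta\in\mathcal E(s')$. By (BM), the order of $s'$ is divisible by $31$ in case (a). In case (b) the centralizer of the image of $s$ is a torus of order $26^2$, so $s'$ is the image of $s$.

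By \cite[Theorem 4.0.1]{Ta}, which extends \cite{Ar} to this inner form, $\pi$ has a parameter $\boxplus\,\pi_i[d_i]$. The $\pi_i$ are self-dual cuspidal representations of general linear groups, the infinitesimal characters match, and each $\pi_\ell$ lies in the local packet of the parameter. The infinitesimal character consists of the integers
\[
\pm(4n+3),\quad\pm(3n+2),\quad\pm(2n+1),\quad\pm n.
\]
Any two differ by more than $1$. So all $d_i=1$, and each $\pi_i$ is regular algebraic up to twist. By \cite[Theorem 2.1.1]{BGGT}, each $\pi_i$ is tempered at the finite places and has a $p$-adic Galois representation, compatible with the local Langlands correspondence at all $\ell\neq p$. Let $\rho$ be the sum of these, normalized to match the Satake parameters, and let $\bar\rho$ be its semi-simplified reduction.

It remains to find the parameter of $\pi_5$ on inertia. In case (a) the centralizer of $s'$ is the torus $\bbF_{125}^\times\times\bbF_5^\times$. So $\Theta$ is induced from a cuspidal character of the Levi subgroup $GL_3\times GL_1$. By \cite{MP}, the cuspidal support of $\pi_5$ is a depth zero representation of this Levi subgroup. Its $GL_3$-component is attached to a character of $\bbF_{125}^\times$ of order divisible by $31$. Arthur's correspondence is compatible with cuspidal support \cite{Mo}. Hence the parameter of $\pi_5$ is tame, and a generator of inertia has an eigenvalue of order divisible by $31$.

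In case (b) the character $\Theta$ is cuspidal, and $\pi_5$ is compactly induced from it. The characteristic polynomial of $s'$ is the product of two distinct, irreducible, self-dual quartics. By \cite{LS}, the parameter of $\pi_5$ is the sum of two irreducible tame representations of dimension $4$, whose eigenvalues on a generator of inertia correspond to the roots of these quartics. In both cases these properties survive reduction modulo $p$.
\end{proof}

\section{The Ree group}

Let $p=3$. Each non-trivial character $\chi$ of the torus of order $31$ in $H(\bbF_5)$ gives an irreducible Deligne--Lusztig character $R_\chi$. There are five of these, each of degree
\[
\frac{(5^2-1)(5^6-1)}{31}=12096=|H(\bbZ)|.
\]
A non-trivial element of $H(\bbZ)$ has order prime to $5$ and to $31$, so $R_\chi$ vanishes on it. Thus $R_\chi$ restricts to the regular representation of $H(\bbZ)$, and \emph{occurs exactly once in $M(Y)$}. The Hecke operators act on this copy by scalars. Let $c_\chi$ be the resulting system.

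On an element $t\neq1$ of the torus, $R_\chi$ is the Gaussian period $\sum\chi(t)^{\pm5^j}$. So it is not constant on the elements of order $31$. By (DL), every other irreducible character of $H(\bbF_5)$ is rational on these elements, hence constant on them.

\begin{lemma}\label{L:block}
The space $M(X)_{\iota\tau^{-1}c_\chi}$ contains a character as in {\rm (a)}.
\end{lemma}
\begin{proof}
For a character $\Theta$ of $\tilde G=G(\bbF_5)\rtimes\langle\sigma\rangle$ put
\[
d(\Theta)=\frac1{|H(\bbF_5)|}\sum_h\Theta(h\sigma)\overline{R_\chi(h)},
\]
the sum being over the elements of $H(\bbF_5)$ of order prime to $3$. The character $R_\chi$ has $3$-defect zero, and the centralizer of $\sigma$ is $H(\bbF_5)\times\langle\sigma\rangle$. So for irreducible $\Theta$ the number $d(\Theta)$ is a generalized decomposition number. By Brauer's second main theorem, all irreducible $\Theta$ with $d(\Theta)\neq0$ lie in one $3$-block. Their restrictions to $G(\bbF_5)$ are irreducible and $\sigma$-invariant, so these also lie in one $3$-block $B$. By Proposition \ref{P:smith}, $d$ takes the value $1$ on $M(X)_{\iota\tau^{-1}c_\chi}$. Hence this space contains a character in $B$. By (BM) it suffices to find one character in $B$ as in (a).

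For $t$ of order $31$, orthogonality of columns gives
\[
\sum_\Theta\overline{d(\Theta)}\,\Theta(t\sigma)=3R_\chi(t).
\]
So there is an irreducible $\Theta$ with $d(\Theta)\neq0$ for which $\Theta(t\sigma)$ depends on $t$. Let $\Delta$ be the subgroup of order $5$ in $(\bbZ/31)^\times$. It permutes the five classes of $t$ transitively. Let it act on character values, fixing the roots of unity of order prime to $31$. Then $\Delta$ does not fix $\Theta$. Nor does it fix the restriction of $\Theta$ to $G(\bbF_5)$, since a group of order $5$ can only act trivially on the three extensions of a character. So some value $\Theta(g)$, with $g\in G(\bbF_5)$, is moved by $\Delta$. The order of $g$ is then divisible by $31$. Thus $g$ commutes with a regular semi-simple element, and is itself semi-simple. By (DL), the restriction of $\Theta$ is as in (a).
\end{proof}

Let $\bar\rho_\chi$ be the representation attached to $\iota\tau^{-1}c_\chi$ by Proposition \ref{P:galois}.

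\begin{prop}\label{P:five}
The five systems $c_\chi$ are distinct, and $\tau^5c_\chi=c_\chi$.
\end{prop}
\begin{proof}
An automorphism of $\bar\bbQ_3$ lifting the Frobenius map takes $R_\chi$ to $R_{\chi^3}$. So $\tau^2c_\chi=c_{\chi^3}$. Since $3$ is a primitive root modulo $31$, cubing permutes the five characters cyclically. Hence the five systems are either distinct, or all equal and fixed by $\tau^2$. In the latter case, by \v Cebotarev's theorem, all elements of the image of $\bar\rho_\chi$ would have characteristic polynomials over $\bbF_3$. This is impossible, since the image contains an element of order $31$, and a primitive $31$st root of unity has degree $30$ over $\bbF_3$.

It follows that $\tr(t\mid M(Y)_c)$, as a function of $t$ of order $31$, is non-constant if and only if $c$ is one of the $c_\chi$. By Corollary \ref{C:symmetry}, $\tau$ permutes these five systems. Its square is a $5$-cycle, so it is a $5$-cycle too.
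\end{proof}

\begin{theorem}\label{T:ree}
The simple group ${}^2G_2(243)$ is the Galois group of an extension of $\bbQ$ unramified outside $3$ and $5$.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the image of $\bar\rho_\chi$. By Proposition \ref{P:five} and the Lang--Steinberg theorem, each class in the system $\tau^{-1}c_\chi$ meets $R={}^2G_2(243)$. By \v Cebotarev's theorem, $\Gamma$ is locally in $R$. Let $z$ be an element of order $31$ in the image of inertia at $5$. By Proposition \ref{P:recognition}, with $N=31$, we need only show that $\langle z\rangle$ is not normal in $\Gamma$.

Suppose that it is. Conjugation on $\langle z\rangle$ gives a character
\[
\psi:\Gal(\bar\bbQ/\bbQ)\to(\bbZ/31)^\times.
\]
It is unramified at $5$, because the inertia group there is cyclic and contains $z$. So it is unramified outside $3$, and as its order divides $30$, it factors through $(\bbZ/9)^\times$. This group is generated by $5$, and $\psi(\Fr_5)=5$ has order $3$. Hence $\psi$ cuts out the cubic field $L=\bbQ(\zeta_9+\zeta_9^{-1})$, in which $5$ is inert.

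The group $\Gal(\bar\bbQ/L)$ preserves the eigenspaces of $z$. Take the determinant on an eigenspace with eigenvalue different from $1$, and let $\lambda$ be its $31$-primary part. Then $\lambda(z)\neq1$, so $\lambda$ is ramified at $5$. It is unramified elsewhere, since the residue field above $3$ is $\bbF_3$. By class field theory it gives a character of $\bbF_{125}^\times$ of order $31$ that is trivial on the units of $L$. So every unit reduces into $\bbF_5^\times$. But the unit $\zeta_9+\zeta_9^{-1}$ is a root of $x^3-3x+1$, which has no root in $\bbF_5$. This is a contradiction.
\end{proof}

\section{The triality groups}

Let $W$ be the Weyl group of type $D_4$. Its elements $w$ with $w^2=-1$ form one class, and the corresponding tori over $\bbF_5$ have order $26^2$. Let $\zeta\in\bbF_{625}$ have order $13$. Let $s\in\hat G(\bbF_5)$ be an element of order $13$ whose image in $SO_8$ has coordinates $(\zeta,\zeta^5,\zeta^2,\zeta^{10})$. It is regular and lies in such a torus. Consider the three cosets
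\[
A_0=\{\pm1,\pm5\},\qquad A_1=\{\pm2,\pm3\},\qquad A_2=\{\pm4,\pm6\}
\]
in $(\bbZ/13)^\times$. The exponents of $s$ on $V$ form $A_0\cup A_1$. On the half-spin representations they are the numbers $(\pm1\pm5\pm2\pm10)/2$, which form $A_1\cup A_2$ and $A_2\cup A_0$. Doubling permutes the $A_i$ cyclically. Hence triality permutes the classes of $s$, $s^2$ and $s^4$ cyclically. Let $R_s$ be the irreducible Deligne--Lusztig character of $G(\bbF_5)$ attached to $s$.

\begin{prop}\label{P:one}
The character $R_s$ occurs exactly once in $M(X)$.
\end{prop}
\begin{proof}
We compute the average of $R_s$ over $G(\bbZ)$. The degree is
\[
\frac{(5^2-1)(5^4-1)^2(5^6-1)}{26^2}=215986176=\frac{31}{25}\,|G(\bbZ)|.
\]
The character vanishes on $\gamma$ unless the semi-simple part of $\gamma$ is conjugate into the torus of order $26^2$. Since $G(\bbZ)$ is perfect, it lies in the image of $Spin_8(\bbF_5)$. This subgroup has index $4$, and it meets the torus in a group of order $13^2$. As $13$ does not divide $|G(\bbZ)|$, only unipotent elements contribute.

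The non-trivial $5$-elements of $G(\bbZ)=\Omega_8^+(2)$ form three classes, permuted by triality, with centralizers of order $300$ \cite{At}. The character $R_s$ takes the same value $Q$ on all three, since on unipotent elements it depends only on the torus. One class contains a $5$-cycle $u\in S_8\subset W(E_8)$. Modulo $5$ it has Jordan blocks $(5,1,1,1)$, so it is regular in the Levi subgroup $GL_1\times SO_6$. Its centralizer in $G$ is connected, and its Springer fiber $\mathcal B_u$ has dimension $2$. By the formula for Green functions \cite{Sho},
\[
Q=\sum_i5^i\,\tr(w\mid H^{2i}(\mathcal B_u)).
\]
By \cite{Lu}, $H^*(\mathcal B_u)$ is the permutation representation of $W$ on the eight vectors $\pm e_i$. Its constituents are the trivial representation in degree $0$, the reflection representation in degree $2$, and a $3$-dimensional one in degree $4$. The trace of $w$ is $0$ on the whole space and on the reflection representation. So $Q=1-25=-24$, and the multiplicity is
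\[
\frac{31}{25}+3\cdot\frac{-24}{300}=1.\qedhere
\]
\end{proof}

Let $x_\ell$, for $\ell\neq5$, be the Satake parameters of this copy of $R_s$. They are semi-simple classes in $\hat G(\bar\bbQ)$. Both $\Gal(\bar\bbQ/\bbQ)$ and $\sigma$ permute the three characters $R_s$, $R_{s^2}$, $R_{s^4}$ cyclically, and each of the three occurs once in $M(X)$. Hence there is a character $e:\Gal(\bar\bbQ/\bbQ)\to\bbZ/3$, of conductor $13$, such that
\begin{equation}\label{E:twist}
g(x_\ell)=\sigma^{e(g)}(x_\ell)
\end{equation}
for all $g$ and $\ell$. Call a prime $p\geq7$ \emph{inert} if $p\not\equiv0,\pm1,\pm5\pmod{13}$, so that $e(\Fr_p)\neq0$. These primes have density $2/3$.

For inert $p$, let $\bar\rho_p$ be the representation attached to this form by Proposition \ref{P:galois}. Let $\Gamma_p$ be its image and $z\in\Gamma_p$ the element of order $13$ given there. By \eqref{E:twist}, the reduction of $x_\ell$ is stable under the composite of the Frobenius map with $\sigma^{\pm1}$, so it meets ${}^3D_4(p)$. Thus $\Gamma_p$ is locally in ${}^3D_4(p)$. The normalizer of $\langle z\rangle$ acts on it through a subgroup of $(\bbZ/13)^\times$ that permutes the eight eigenvalues freely. The order of this subgroup therefore divides $4$.

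\begin{theorem}\label{T:explicit}
Let $p$ be an odd prime with $p\equiv2,6,7,11\pmod{13}$ and $p\not\equiv13,17\pmod{20}$. Then ${}^3D_4(p)$ is the Galois group of an extension of $\bbQ$ unramified outside $5$ and $p$.
\end{theorem}
\begin{proof}
Here $13$ divides $p^4-p^2+1$. By Proposition \ref{P:recognition}, either $\Gamma_p\cong{}^3D_4(p)$ or $\langle z\rangle$ is normal. In the latter case conjugation on $\langle z\rangle$ gives a character $\psi$ of order dividing $4$, unramified outside $p$, for which $\psi(\Fr_5)=5$ has order $4$. By the Kronecker--Weber theorem, $p\equiv1\pmod4$ and $5$ is not a square modulo $p$. That is, $p\equiv13$ or $17\pmod{20}$.
\end{proof}

For the other inert primes we use the reduction of rational classes from \cite[Sections 2--4]{MS}, twisted by triality. Call $\ell$ \emph{regular} if $x_\ell$ has eight distinct eigenvalues on $V$. For such $\ell$ choose a representative $x$ in the maximal torus of $\hat G$. Its stabilizer in $W$ is trivial. By \eqref{E:twist}, for each $g$ there is a unique $\varphi_\ell(g)\in W\sigma^{e(g)}$ with $g(x)=\varphi_\ell(g)^{-1}x$. This defines a homomorphism
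\[
\varphi_\ell:\Gal(\bar\bbQ/\bbQ)\to W\rtimes\langle\sigma\rangle.
\]
Suppose that $p\neq\ell$ is inert and that the eigenvalues remain distinct modulo $p$. Reducing the defining equation, we see that the reduction of $x_\ell$ is a regular class of ${}^3D_4(p)$ lying in the torus of type $\varphi_\ell(\Fr_p)$. This torus has order $p^4-p^2+1$ exactly when $\varphi_\ell(\Fr_p)$ has order $12$. One quarter of the elements of $W\sigma^{\pm1}$ have this order.

\begin{lemma}\label{L:independent}
For every finite Galois extension $M$ of $\bbQ$ containing $\zeta_{260}$ there is a regular $\ell$ such that $\varphi_\ell(\Gal(\bar\bbQ/M))=W$.
\end{lemma}
\begin{proof}
Choose seven large primes $p_j\equiv7\pmod{260}$, and places above them, with the same Frobenius element in $\Gal(M/\bbQ)$. By the proof of Theorem \ref{T:explicit}, $\Gamma_{p_j}\cong{}^3D_4(p_j)$. These simple groups are pairwise non-isomorphic, so the Galois group maps onto their product. Each acts by $V$ or one of its twists, so all characteristic polynomials of ${}^3D_4(p_j)$ occur in $\Gamma_{p_j}$. Such a polynomial determines a semi-simple class, since its Frobenius conjugates are the polynomials on the two twists of $V$. For large $p_j$, every maximal torus has an element with eight distinct eigenvalues. By \v Cebotarev's theorem we can therefore choose $\ell$ so that $x_\ell$ reduces modulo $p_j$ to such an element in the $j$-th of the seven tori. Then $\ell$ is regular.

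Let $W'=\varphi_\ell(\Gal(\bar\bbQ/M))$. The elements $\varphi_\ell(\Fr_{p_j})$ normalize $W'$ and lie in one coset of it. After replacing $\sigma$ by its inverse if necessary, they represent all $W$-classes in $W\sigma$. After a conjugation we may assume that the coset is $W'\sigma$.

Recall that $W$ has a normal extraspecial subgroup $E$ of order $32$ with center $\{\pm1\}$. The quotient $(W\rtimes\langle\sigma\rangle)/E$ is $S_3\times\bbZ/3$, and it acts irreducibly on $E/\{\pm1\}$. The image of $W'$ in $S_3$ meets all conjugacy classes, so it is $S_3$. The coset $W'\sigma$ contains an element of order $12$. Its cube lies in $W'$ and has square $-1$, so it is a non-central element of $E$. By irreducibility $W'$ contains $E$. Hence $W'=W$.
\end{proof}

\begin{theorem}\label{T:density}
For all primes $p\not\equiv\pm1,\pm5\pmod{13}$ outside a set of density zero, ${}^3D_4(p)$ is the Galois group of an extension of $\bbQ$ unramified outside $5$ and $p$. In particular this holds for a set of primes of density $2/3$.
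\end{theorem}
\begin{proof}
Applying Lemma \ref{L:independent} repeatedly, we find regular primes $\ell_1,\ldots,\ell_n$ such that the $\varphi_{\ell_i}$ together map $\Gal(\bar\bbQ/\bbQ(\zeta_{260}))$ onto $W^n$. Discard the finitely many $p$ that equal some $\ell_i$, or modulo which some $x_{\ell_i}$ has a repeated eigenvalue. By \v Cebotarev's theorem, for all inert $p$ outside a set of relative density $(3/4)^n+(1/4)^n$, one of the elements $\varphi_{\ell_i}(\Fr_p)$ has order $12$ and another does not.

Let $p$ be such a prime and $m=p^4-p^2+1$. The first element shows that $|\Gamma_p|$ is divisible by a prime divisor $N$ of $m$, and $N\geq13$. The second gives $y\in\Gamma_p$ of order prime to $pm$, with eight distinct eigenvalues. In particular $y^4\neq1$. If $\Gamma_p\not\cong{}^3D_4(p)$, then by Proposition \ref{P:recognition} the group $\langle z\rangle$ is normal and $13$ divides $m$. Then $y^4$ commutes with $z$, contrary to $(*)$. So $\Gamma_p\cong{}^3D_4(p)$. Letting $n$ tend to infinity proves the theorem.
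\end{proof}

\end{document}
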